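# On the path distribution of a test particle in an ideal gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuzovlev's exact relations connect the many-particle correlations of a test particle in an ideal gas with density derivatives of its path distribution. We prove them rigorously and add a second family, due to Galilean invariance, which connects the correlations with spatial gradients at one fixed density. Continuation to imaginary drift velocity then gives estimates valid at all times, for any density, mass and dimension $d$. The path distribution is analytic and bounded by $Ct^{-d/2}$, and its long-wave Fourier modes decay at least as $\exp[-c(q^2t)^{2/3}]$. For $d\ge2$ the absolute weight of the pair correlation grows without bound. Nevertheless, in the Boltzmann–Grad limit the distribution and the Fourier modes of all integrated correlations converge to their Boltzmann–Lorentz values, uniformly in time.

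## 1. Introduction

Bogoliubov's hierarchy [1] describes a gas exactly, but it seldom yields a statement that holds at all times. One such statement is due to Kuzovlev [2]. For a test particle (TP) in an equilibrium ideal gas of density $n$, he introduced the irreducible correlations $V_k$ between the TP's past displacement and $k$ atoms, and formally derived

$$
\frac{\partial V_k}{\partial n}=\int V_{k+1}\,dx_{k+1}. \tag{1}
$$

He inferred that correlations of every order matter and that the Boltzmann–Lorentz equation is not the low-density limit.¹ However, (1) only compares gases of different densities. By itself it bounds neither the path distribution nor the correlations.

Rigorous work on this system, the Rayleigh gas, has mostly concerned limits: low density, large mass or weak coupling.² At fixed parameters there are variance bounds for hard points on a line [3] and ergodic theorems for a confined particle [4]. I know of no published all-time estimate of the path distribution of an unconfined TP at fixed density and mass in $d\ge2$.

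Here I obtain such estimates by completing (1). Relation (1) reflects the freedom to change the density of the Maxwell distribution. One may also change its drift, and Galilean invariance says exactly what this does to the path. An imaginary drift then damps the Fourier transform of the path distribution, much as imaginary spin rotations damp correlations in the argument of McBryan and Spencer [5]. The cost is small, because only the atoms actually met need be made to drift. No assumption on recollisions or mixing is used.

We first express the correlations through the region swept by the TP. We then derive (1) together with its Galilean partner (Theorem 1), and from them the main estimates (Theorem 2). After that we measure the size of the correlations (Theorem 3) and pass to the Boltzmann–Grad limit uniformly in time (Theorem 4).

> ¹ See also [6,7] for extensions to fluids. Ref. [6] contains the formal version of our formula (10), and argues that a bounded correlation volume forces power-law tails of the path distribution. In probability theory, identities like (1) are known as perturbation formulas for Poisson processes [8].
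>
> ² The Boltzmann limit at fixed time goes back to Gallavotti and Spohn for static scatterers [9]; for moving atoms see [10]. For hard spheres on a torus, Matthies and Syntaka [11] obtain an $L^1$ error $a^\alpha$, $\alpha<11/52$, up to times that are a small negative power of the diameter $a$. Diverging times are also reached in [12] for related models. Large mass is treated in [13] and weak coupling in [14].

## 2. The equilibrium dynamics and cumulant distribution functions

Set the temperature and the atomic mass equal to one. The TP has mass $M$, position $R(s)$ and velocity $U(s)$, with $R(0)=0$. The atoms interact only with the TP, through a potential $\Phi\in C^2(\mathbb R^d)$, $\Phi\ge0$, which vanishes at distances $\ge a$. An atom within distance $a$ of the TP is said to be *in range*. Its state is $x=(\rho,v)$, where $\rho$ is its position relative to the TP and $v$ its velocity.

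Let $G$ and $G_M$ be the Maxwell velocity densities for masses $1$ and $M$. In equilibrium $U=U(0)$ has density $G_M$. The atoms form an independent Poisson configuration $\omega$ of intensity

$$
\mu(dx)=nf(x)\,dx,\qquad f(x)=e^{-\Phi(\rho)}G(v).
$$

Angle brackets denote the equilibrium average. With $\kappa_d$ the volume of the unit ball, put

$$
\varepsilon=n\kappa_da^d,\qquad \nu=n\kappa_{d-1}a^{d-1},\qquad N=1+\varepsilon+\nu t,\qquad \ell=t/\sqrt N. \tag{2}
$$

Thus $N$ measures the number of collisions in time $t$, and $\ell\sim\sqrt{t/\nu}$ for large $t$. Until Section 6, constants $C,c>0$ depend only on $d$, $M$ and the indices they carry.

We repeatedly use the Mecke formula [15, Ch. 4]. For $A\ge0$, with the sum taken over ordered tuples of distinct atoms,

$$
\Big\langle\sum_{x_1,\dots,x_k\in\omega}A(x_1,\dots,x_k,\omega)\Big\rangle
=\int\big\langle A(x_1,\dots,x_k,\omega+x_1+\dots+x_k)\big\rangle\,d\mu^k. \tag{3}
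$$

**The dynamics.** Almost surely, Newton's equations have a unique solution in which only finitely many atoms come in range during any bounded time interval. The state $(U,\omega)$ seen from the TP is stationary.

To see this, restrict $\omega$ to a cube of side $L$ centred on the TP and close the cube into a torus. The finite system preserves its equilibrium law by Liouville's theorem. Hence, uniformly in $L$, the TP stays within distance $r$ of the origin for $|s|\le t$ with probability at least $1-Ct/r$. During this time an atom departs from free flight by at most $t^2\sup|\nabla\Phi|$. By the Maxwellian tails, the probability that a periodic image, or an atom of $\omega$ outside the cube, reaches a given ball tends to zero as $L\to\infty$. Letting $L\to\infty$ and then $r\to\infty$ gives existence and stationarity. Two solutions of the stated kind together involve finitely many atoms, so they coincide.

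**The cumulants.** By stationarity we may put the observation time at $0$. The path $\Delta=R(0)-R(-t)$ is then a function of the present state $(U,\omega)$. As in [2], let $n^kF_k(t,\Delta,U,x_1,\dots,x_k)$ be the joint density of $\Delta$, $U$ and the presence of atoms at $x_1,\dots,x_k$. Define $V_k$ by

$$
F_k=\sum_{I\subset\{1,\dots,k\}}V_{|I|}(x_I)\prod_{j\notin I}f(x_j).
$$

Both are understood as measures in $(\Delta,U)$. Write $D_xB(\omega)=B(\omega+x)-B(\omega)$. For a bounded function $B(\Delta,U)$, formula (3) and inclusion–exclusion give

$$
\int V_kB\,d\Delta\,dU=f(x_1)\cdots f(x_k)\,\langle D_{x_1}\cdots D_{x_k}B\rangle. \tag{4}
$$

**The swept set.** Traced backwards, an atom flies freely until it first comes in range. The atoms met during $[-t,0]$ are therefore those of $\xi=\omega\cap S$, where

$$
S=\{(\rho,v):\ |\rho+vs-R(s)|\le a\ \text{ for some }s\in[-t,0]\}.
$$

For any finite configuration $\xi$, let $S(U,\xi)$ be this set for the system containing only $\xi$. By uniqueness of the motion, the atoms met form the only finite $\xi\subset\omega$ with $\omega\cap S(U,\xi)=\xi$. Applying (3) gives a formula of Gallavotti's type [9]:

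$$
\langle A(U,\xi)\rangle=\sum_{j\ge0}\frac1{j!}\int G_M\,dU\int_{\xi\subset S(U,\xi)}A\;e^{-\mu(S)}\,d\mu^j,\qquad \xi=\{x_1,\dots,x_j\}. \tag{5}
$$

It also shows that, given $(U,\xi)$, the other atoms are Poisson with intensity $\mu$ outside $S$.

A ball of radius $a$ moving along a curve of length $l$ sweeps a volume at most $\kappa_da^d+\kappa_{d-1}a^{d-1}l$. Apply this to the curve $R(s)-vs$, and let $\Theta=t^{-1}\int_{-t}^0|U(s)|\,ds$ be the mean speed. For any $w(v)\ge0$ we get

$$
\int_Sw\,d\mu\le N(1+\Theta)\int(1+|v|)\,w\,G\,dv. \tag{6}
$$

Jensen's inequality and stationarity give, for $\theta\ge0$,

$$
\langle e^{\theta\Theta}\rangle\le\langle e^{\theta|U|}\rangle\le e^{C(\theta+\theta^2)}. \tag{7}
$$

**The generating functional.** Call a complex function $h(x)$ *admissible* if $|h|\le H(v)$ with $H$ growing at most exponentially. Set

$$
Z[h]=\prod_{x\in\xi}\big(1+h(x)\big)\,\exp\Big(-\int_Sh\,d\mu\Big). \tag{8}
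$$

Inserting $Z[h]$ into (5) replaces $\mu$ by $(1+h)\mu$. For real $h\ge-1$ and $A=1$, the resulting sum is the probability that a suitable $\xi$ exists in a gas of that intensity. Hence $\langle Z[h]\rangle\le1$.

For complex $h$ define $h_*$ by $1+h_*=|1+h|^4$. Then

$$
|Z[h]|^2=Z[h_*]^{1/2}\exp\Big(\tfrac12\int_S(h_*-4\,\mathrm{Re}\,h)\,d\mu\Big),\qquad h_*-4\,\mathrm{Re}\,h\le8(H^2+H^4).
$$

The Cauchy–Schwarz inequality, (6) and (7) yield the basic bound

$$
\langle|Z[h]|^2\rangle\le e^{C(\delta N+\delta^2N^2)},\qquad \delta=\int(1+|v|)(H^2+H^4)\,G\,dv. \tag{9}
$$

It is essential that $\delta$ is of second order in $h$.

The variable $Z^*_H=Z[H]\exp(2\int_SH\,d\mu)$ is integrable by (6), (7) and (9). Each power of it is bounded by a variable of the same form, so all its moments are finite. Such powers dominate $Z[h]$ and its derivatives with respect to parameters. This justifies the differentiations under the average made below, and shows that analytic dependence of $h$ on parameters passes to the averages.

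We now claim that, for bounded $B(\Delta,U)$ and admissible $g_1,\dots,g_k$,

$$
n^k\int V_k\,B\,g_1(x_1)\cdots g_k(x_k)=\partial_{\theta_1}\cdots\partial_{\theta_k}\Big\langle B\,Z\Big[\sum_j\theta_jg_j\Big]\Big\rangle\Big|_{\theta=0}, \tag{10}
$$

where the left side is integrated over all variables and converges absolutely.

Suppose first that $h=\sum_j\theta_jg_j$ has bounded support. The atoms outside $S$ are Poisson, so

$$
\langle BZ[h]\rangle=e^{-\int h\,d\mu}\Big\langle B\prod_{x\in\omega}(1+h(x))\Big\rangle=\sum_{k\ge0}\frac1{k!}\int h^{\otimes k}\langle D_{x_1}\cdots D_{x_k}B\rangle\,d\mu^k.
$$

The second equality follows by expanding the product and using (3). With (4) this proves (10) in this case. The general case follows by dominated convergence once the left side is known to converge absolutely.

For this, let $\Lambda_j$ be the set of $x$ whose free flight during $[-t,0]$ meets the ball of radius $j+a$ about the origin. The integral $\int_{\Lambda_j}H\,d\mu$ grows polynomially in $j$. Given $\omega,x_1,\dots,x_k$, take the least integer $j\ge1$ such that the TP stays within distance $j$ of the origin for all $2^k$ configurations $\omega+x_I$. If some $x_i\notin\Lambda_j$, adding it changes none of these paths, and the difference in (4) vanishes. Also, $t\Theta(\omega+x_I)\ge j-1$ for some $I$. By (3), the absolute integral is therefore at most

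$$
2^k\sup|B|\sum_{j\ge1}\sum_I\Big(\int_{\Lambda_j}H\,d\mu\Big)^{k-|I|}\Big\langle\Big(\sum_{x\in\omega\cap\Lambda_j}H\Big)^{|I|}\mathbf 1_{\{t\Theta\ge j-1\}}\Big\rangle .
$$

This is finite by the Cauchy–Schwarz inequality and (7).

## 3. Relation of many-particle correlations to gradients of the path distribution

For $z>0$ and $u\in\mathbb R^d$ put

$$
\psi(v)=z\,e^{u\cdot v-u^2/2},\qquad J_u=e^{Mu\cdot U-Mu^2/2}.
$$

Take a smooth compactly supported $\chi(\rho,v)$, and define $h$ by

$$
1+h(\rho,v)=\psi(v)\,[1+\chi(\rho,v-u)].
$$

Insert $J_uZ[h]$ into (5). The density of $U$ becomes $G_M(U-u)$, and the intensity becomes

$$
zn\,e^{-\Phi(\rho)}G(v-u)\,[1+\chi(\rho,v-u)].
$$

Now shift all velocities by $u$. By Galilean invariance $R(s)$ becomes $R(s)+us$, so $\Delta$ becomes $\Delta+ut$ and $S$ is translated by $u$ in velocity. What remains is the sum (5) at density $zn$, with $Z[\chi]$ inserted. Thus

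$$
\big\langle J_u\,Z[h]\,B(\Delta-ut,\,U-u)\big\rangle_n=\big\langle Z[\chi]\,B(\Delta,U)\big\rangle_{zn}. \tag{11}
$$

Let $B$ be smooth and compactly supported, and replace $\chi$ by $\theta\chi$. To first order in $z-1$ and $u$,

$$
h=\theta\chi+(z-1)(1+\theta\chi)+u\cdot\big[v+\theta(v\chi-\nabla_v\chi)\big].
$$

Differentiate (11) $k$ times in $\theta$ and once in $z$, at $\theta=0$, $z=1$, $u=0$. By (10),

$$
n^{k+1}\!\int V_{k+1}B\chi^{\otimes k}+kn^k\!\int V_kB\chi^{\otimes k}=n\,\partial_n\Big(n^k\!\int V_kB\chi^{\otimes k}\Big),
$$

which is (1) tested against $B\chi^{\otimes k}$. Differentiating in $u$ instead of $z$ gives

$$
n\int v_{k+1}V_{k+1}B\chi^{\otimes k}+\int V_k\Big[MU-t\nabla_\Delta-\nabla_U+\sum_{j\le k}(v_j-\nabla_{v_j})\Big]B\chi^{\otimes k}=0.
$$

The $V_k$ are symmetric in the atoms, so polarization in $\chi$ proves the following.

**Theorem 1.** *For all $t,n>0$ and $k\ge0$, the cumulants are absolutely integrable with any weight exponential in the atomic velocities. In the sense of distributions they satisfy (1) and*

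$$
n\int v_{k+1}V_{k+1}\,dx_{k+1}=-\Big[t\nabla_\Delta+(\nabla_U+MU)+\sum_{j=1}^k(\nabla_{v_j}+v_j)\Big]V_k. \tag{12}
$$

Both sides of (12) refer to the same gas. Moreover, the time appears as an explicit factor of the spatial gradient. This is what forces the distribution to spread.

## 4. Probability law of the path at arbitrary time and density

Let $W(t,\Delta;n)=\int V_0\,dU$ be the path distribution and $\hat W(t,q;n)=\langle e^{iq\cdot\Delta}\rangle$ its Fourier transform, the self intermediate scattering function. By (1), the integrated correlations of [2] are

$$
W_k=n^k\int V_k\,dU\,dx_1\cdots dx_k=n^k\partial_n^kW,\qquad W_0=W.
$$

Taking $\chi=0$ and $B=e^{iq\cdot\Delta}$ in (11) gives

$$
\big\langle J_u\,Z[\psi-1]\,e^{iq\cdot\Delta}\big\rangle_n=e^{iq\cdot ut}\,\hat W(t,q;zn). \tag{13}
$$

The left side is an entire function of $(z,u)\in\mathbb C\times\mathbb C^d$. At $u=0$ it extends $\hat W$ to an entire function of the density. Then (13) holds for all complex $z$ and $u$.

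Let $|z-1|\le N^{-1/2}$ and $|u|=y/\sqrt N\le1$. Then $|\psi-1|\le C(1+y)N^{-1/2}e^{2|v|}$, so in (9) we have $\delta N\le C(1+y^2)$. Also $\langle|J_u|^2\rangle\le C$. Hence

$$
\big\langle|J_u\,Z[\psi-1]|\big\rangle\le Ce^{Cy^4}. \tag{14}
$$

Choose the imaginary drift $u=-iyN^{-1/2}q/|q|$. Then $e^{iq\cdot ut}=e^{y|q|\ell}$, and (13), (14) give

$$
|\hat W(t,q;zn)|\le C\exp\big(Cy^4-y|q|\ell\big),\qquad 0\le y\le\sqrt N .
$$

With $y=\min\{\sqrt N,\,(|q|\ell/2C)^{1/3}\}$ this becomes

$$
|\hat W(t,q;zn)|\le Ce^{-c\Omega},\qquad \Omega=\min\{(|q|\ell)^{4/3},\,|q|t\}\ \ge\ |q|\ell-1. \tag{15}
$$

Cauchy's estimate on the disc $|z-1|\le N^{-1/2}$, followed by Fourier inversion, gives the main result of the paper.

**Theorem 2.** *For every dimension $d\ge1$, mass $M$, density $n$, time $t>0$ and order $k\ge0$,*

$$
|\hat W_k(t,q)|\le C\,k!\,N^{k/2}\exp\big[-c\min\{(|q|\ell)^{4/3},\,|q|t\}\big]. \tag{16}
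$$

*The $W_k$ are real-analytic functions of $\Delta$, and for every multi-index $\alpha$,*

$$
\sup_\Delta|\partial_\Delta^\alpha W_k(t,\Delta)|\le C_{k,\alpha}\,N^{k/2}\,\ell^{-d-|\alpha|}. \tag{17}
$$

*The constants do not depend on the density, or on the range, height or shape of the potential.*

In particular, at fixed parameters, $t\ge1$ and $|q|\le1$, there are $C',c'>0$ such that

$$
|\hat W(t,q)|\le C'e^{-c'(q^2t)^{2/3}},\qquad \sup_\Delta W(t,\Delta)\le C't^{-d/2}.
$$

Three consequences follow.

*(a) The motion is never subdiffusive.* For a unit vector $e$ let $\sigma^2=\langle(e\cdot\Delta)^2\rangle$. We have $\mathrm{Re}\,\hat W(t,pe)\ge1-p^2\sigma^2/2$ for real $p$. By (16), $|\hat W|\le1/2$ when $p$ is a large fixed multiple of $1/\ell$. Hence $\sigma^2\ge c\ell^2$.

*(b) For $d\ge3$ the TP escapes to infinity.* Let $0<\gamma<1/2-1/d$. By (17), the probabilities of $|R(j)|\le2j^\gamma$ are summable over integers $j$. By (7), so are those of $\int_j^{j+1}|U|\,ds>j^\gamma/2$. Thus almost surely $|R(t)|\ge t^\gamma$ for all large $t$.

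*(c) Every diffusive limit theorem is local.* Suppose $\Delta/\sqrt t$ converges in law along some sequence $t\to\infty$. Then (16) permits dominated convergence in the Fourier integral, so the densities $t^{d/2}W(t,\sqrt t\,\cdot)$ converge uniformly with all their derivatives.

## 5. Size of the many-particle correlations

The integrals $W_k$ allow cancellation between positive and negative parts of $V_k$. To detect these parts, consider the momentum moments

$$
K_k(t,\Delta)=n^k\int V_k\prod_{j=1}^k(e\cdot v_j)\,dU\,dx_1\cdots dx_k .
$$

For a smooth compactly supported $B(\Delta)$ with $|B|\le1$, define the entire function

$$
\Gamma(\theta,\tau)=\Big\langle B\,J_{\tau e}\,Z\Big[\theta\,\frac{e^{\tau e\cdot v-\tau^2/2}-1}{\tau}\Big]\Big\rangle=\sum_{j,l\ge0}\Gamma_{jl}\,\theta^j\tau^l .
$$

By (9), $|\Gamma|\le C$ for $|\theta|\le N^{-1/2}$ and $|\tau|\le1$. Therefore $|\Gamma_{jl}|\le CN^{j/2}$.

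By (10), $\int BK_k=k!\,\Gamma_{k0}$. By (11), $\Gamma(\theta,\theta)=\int B(\Delta)\,W(t,\Delta-\theta te)\,d\Delta$ for real $\theta$, so

$$
\int B\,(-t\,e\cdot\nabla)^kW=k!\sum_{j+l=k}\Gamma_{jl}.
$$

Taking the supremum over $B$, we obtain

$$
\|K_k-(-t\,e\cdot\nabla)^kW\|_1\le C_kN^{(k-1)/2} \tag{18}
$$

and $\|K_k\|_1\le C_kN^{k/2}$. At $q=e/\sigma$ we have $|\hat W|\ge1/2$, so $\|(t\,e\cdot\nabla)^kW\|_1\ge\frac12(t/\sigma)^k$. Hence

$$
\tfrac12(t/\sigma)^k-C_kN^{(k-1)/2}\ \le\ \|K_k\|_1\ \le\ C_kN^{k/2}. \tag{19}
$$

The pair correlation can thus stay bounded only if the motion is ballistic. We now exclude this for $d\ge2$ and $\Phi\not\equiv0$, using a very fast atom as a probe.

By the ergodic theorem, $R(s)/s$ tends to the same limit $\bar U$ as $s\to+\infty$ and as $s\to-\infty$, almost surely and in $L^2$. This limit is the conditional mean of $U$ given the invariant events. Let $g$ be a bounded function of $\bar U$.

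Let $A$ be either $1$ or a component of $U$, and let $\alpha(\rho,v)$ be smooth with compact support. Since $g$ is conserved, the time derivative of $A\sum_{x\in\omega}\alpha(x)/f(x)$ is orthogonal to $g$. Along the motion, $\frac{d}{ds}(\Phi+v^2/2)=-U\cdot\nabla\Phi$. Hence (3) gives

$$
\int\Big\langle g(\omega+x)\Big\{A\big[(v-U)\cdot\nabla_\rho\alpha-\nabla\Phi\cdot\nabla_v\alpha-\alpha\,U\cdot\nabla\Phi\big]+\alpha\dot A\Big\}\Big\rangle dx=0. \tag{20}
$$

Here $|\dot A|$ is bounded by a constant times the number of atoms in range, including $x$.

Put $v=pe+w$, keep $\alpha$ a fixed function of $(\rho,w)$, and let $p\to\infty$. Write $g_p$ for $g(\omega+x)$, and let $g_\infty$ be a weak-$*$ limit along a subsequence.

An atom with $\rho\cdot e\ge2a$ never meets the TP in the future unless $\sup_{s>0}|R(s)|/s>p-|w|$. By the maximal ergodic theorem in $L^2$, this has probability $O(p^{-2})$. For $\rho\cdot e\le-2a$ the same holds in the past. Either half of the trajectory determines $\bar U$. So for $|\rho\cdot e|\ge2a$ we have $g_p=g$, except with probability $O(p^{-2})$.

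Dividing (20) by $p$ shows that $\langle Ag_\infty\rangle$ is constant along lines parallel to $e$. Therefore $\langle Ag_\infty\rangle=\langle Ag\rangle$ for almost all $(\rho,w)$.

Now take $A=1$ and $\alpha=\zeta(\rho_\perp)\,\eta(\rho\cdot e)\,\beta(w)$, where $\rho_\perp$ is the part of $\rho$ orthogonal to $e$. Choose $\int\beta=1$, $\eta=1$ on $[-2a,2a]$, and $\zeta=\rho\cdot e'$ for $|\rho_\perp|\le a$, with $e'\perp e$ a unit vector.

The term of (20) proportional to $p$ is $O(1/p)$, since $g_p=g$ on the support of $\eta'$ up to the small event above, and $\int\eta'=0$. In the limit, the other terms containing derivatives of $\alpha$ integrate to zero. There remains

$$
0=-\langle gU\rangle\cdot\int(\rho\cdot e')\,\nabla\Phi\,d\rho=\langle gU\rangle\cdot e'\int\Phi\,d\rho .
$$

Since $e'$ and $g$ are arbitrary and $\langle gU\rangle=\langle g\bar U\rangle$, we get $\bar U=0$. Hence $\sigma=o(t)$, and we have proved:

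**Theorem 3.** *Inequalities (18) and (19) hold for all $k\ge1$, $t$ and $n$. If the spreading is normal, $\sigma^2=O(t)$, then $\|K_k\|_1$ is of exact order $t^{k/2}$ for every $k$. Without any assumption on the spreading, if $d\ge2$ and $\Phi\not\equiv0$, then at every density*

$$
n\int|v|\,|V_1|\,d\Delta\,dU\,dx\ \ge\ \|K_1\|_1\ \longrightarrow\ \infty\qquad(t\to\infty).
$$

## 6. Relation to the Boltzmann–Lorentz equation

Let $d\ge2$, $\Phi(\rho)=\Phi_1(\rho/a)$ and $a\le1$, with $\nu$ fixed, so that $\varepsilon=O(a)$. Constants may now depend also on $\Phi_1$ and, locally uniformly, on $\nu$.

The incoming flux on the sphere $|\rho|=a$, with surface element $d\Sigma$, and its total mass are

$$
\pi_U(dx)=n\,[(U-v)\cdot\rho/a]_+\,G(v)\,d\Sigma(\rho)\,dv,\qquad \lambda(U)=\nu\int|v-U|\,G\,dv .
$$

Let $U'$ be the velocity of the TP when, in the two-body motion, the atom leaves the range. Almost every entering atom does leave, by conservation of phase volume. The Boltzmann–Lorentz velocity process has the generator

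$$
\mathcal Qb(U)=\int\pi_U(dx)\,[b(U')-b(U)],
$$

which does not depend on $a$. It does not explode, since energy conservation gives $\mathcal Q|U|^2\le C(1+|U|^2)$.

Its path distribution $W_B(t,\Delta;\nu)$ has Fourier transform $\hat W_B=\int G_M\,b(t,U)\,dU$, where

$$
\partial_tb=iq\cdot U\,b+\mathcal Qb,\qquad b(0,U)=1,\qquad |b|\le1.
$$

We first need a comparison at finite time; Theorem 2 will then remove the time restriction.

**Incoming atoms are almost always new.** Let

$$
\mathcal E=\Big\langle\int\pi_U(dx)\,\mathbf 1\{\,|\rho-vs-R(-s)|\le a\ \text{ for some }s>0\,\}\Big\rangle
$$

be the mean flux along lines that meet the past path. Let $\tau$ be the time since an atom was last in range. The path is straight on $[-\tau,0]$, so only $s\ge\tau$ contributes. Given $U$, the probability of $\tau\le s$ is at most $\varepsilon+\lambda(U)s$, which bounds the measure of the set swept by a straight path. Hence $s\le a$ contributes $O(a)$.

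For $s\in[2^ja,2^{j+1}a]$, $j\ge0$, the velocity $v$ must lie within $2^{1-j}$ of the curve $-R(-s)/s$. The length of this piece of the curve satisfies

$$
l_j\le\int_{2^ja}^{2^{j+1}a}\Big(\frac{|U(-s)|}{s}+\frac{|R(-s)|}{s^2}\Big)ds .
$$

By stationarity, each moment of $l_j$ is bounded uniformly in $j$ and $a$. The flux of such atoms is at most

$$
C(1+|U|)(1+l_j)\,2^{-j(d-1)}\,\mathbf 1_{\{\tau\le2^{j+1}a\}} .
$$

By Hölder's inequality its mean is at most $C_\gamma(2^ja)^\gamma2^{-j(d-1)}$ for any $\gamma\in(0,1)$. Summing over $j$,

$$
\mathcal E\le C_\gamma a^\gamma. \tag{21}
$$

**Comparison at finite time.** We work on the torus of Section 2 and let $L\to\infty$ at fixed $a$ and $t$, so that encounters with periodic images drop out. By Liouville's theorem, entries into the range occur at rate $\pi_U(dx)$, the rest of the state having the equilibrium law. The same holds for exits, with the outgoing flux.

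For $0\le s\le t$ define $Y(s)$ as follows.

- If no atom is in range, $Y=e^{iq\cdot R(s)}b(t-s,U(s))$.
- If exactly one is in range and the two-body motion would take it out, use the same expression with $U'$ in place of $U(s)$.
- Otherwise $Y=0$.

Then $\langle Y(0)\rangle=\hat W_B+O(a)$ and $\langle Y(t)\rangle=\hat W+O(a)$. We list the ways in which $Y$ changes.

While one atom is in range, $|\dot Y|\le|q|\,|U-U'|+2\lambda(U')$. Since $M|U'|^2\le M|U|^2+|v|^2+2\sup\Phi_1$, this contributes at most $C(1+|q|)a$ per unit time. The exit of a lone atom causes no jump. Entries and exits while another atom is in range occur at rate $O(a)$, and each changes $Y$ by at most $2$.

While the range is empty, $\dot Y=-e^{iq\cdot R(s)}\mathcal Qb$. An entry into the empty range causes the jump $e^{iq\cdot R(s)}[b(U')-b(U)]$. In the flux average of this jump, the past displacement is that of the configuration $\omega+x$. It equals the past displacement of $\omega$ unless $x$ is counted in $\mathcal E$. So these two contributions cancel up to $4\mathcal E$ per unit time.

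Adding the contributions and using (21),

$$
|\hat W-\hat W_B|\le P:=C_\gamma(1+t)(1+|q|)\,a^\gamma. \tag{22}
$$

**All times and all orders.** By (15), uniformly in $a$, the function $\hat W(t,q;zn)$ is bounded on the disc $|z-1|<c/\sqrt{1+t}$ by

$$
P_*=C\exp\big(-c|q|t/\sqrt{1+t}\,\big).
$$

By (22) and Vitali's theorem, $\hat W_B(t,q;z\nu)$ extends analytically to this disc with the same bound.

Let $X$ be the difference of the two functions, with half the real diameter rescaled to $[-1,1]$. On this interval $\|X\|\le C\min(P,P_*)$, and Cauchy's estimate gives $\|X^{(m)}\|\le C_mP_*$, in the supremum norm. Apply the standard interpolation inequality

$$
|X^{(k)}(0)|\le C_m\|X\|^{1-k/m}\big(\|X\|+\|X^{(m)}\|\big)^{k/m},\qquad m>k,
$$

with $m$ large. For any $\beta\in(0,1)$ it gives

$$
|\hat W_k-\nu^k\partial_\nu^k\hat W_B|\le C_{k,\beta}\,(1+t)^{k/2}P^\beta P_*^{1-\beta}. \tag{23}
$$

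For fixed $q\ne0$, the last factor decays faster than any power of $t$. For $q=0$ the left side vanishes. For $k=0$ and $t\ge1$, the integral of (23) over $q$ is at most a constant times $a^{\gamma\beta}t^{\beta-d/2}$. Since $\gamma\beta$ can be taken arbitrarily close to $1$, we conclude:

**Theorem 4.** *Let $d\ge2$ and $0<\gamma<1$. In the Boltzmann–Grad limit,*

$$
\sup_{t\ge1}\ \sup_\Delta\,|W(t,\Delta)-W_B(t,\Delta)|\le C_\gamma a^\gamma,
$$

*and for every $k\ge0$ and every wave vector $q$,*

$$
\sup_{t\ge0}\,\big|\hat W_k(t,q)-\nu^k\partial_\nu^k\hat W_B(t,q)\big|\le C_{k,q,\gamma}\,a^\gamma .
$$

Summing (23) over a lattice of wave vectors gives the same rate, uniformly in position and in $t\ge1$, for each $W_k$ wrapped on a fixed torus.

## 7. Discussion and resume

Relation (1) turns out to be the density component of the identity (11). The drift component (12) is closed at one density, and its finite form (13) controls the path distribution for all times. Theorems 1 and 2 use only the finite range of the interaction, Galilean invariance and the existence of a stationary equilibrium dynamics with Poisson statistics. This is why their constants ignore the shape of the potential.

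The results also separate two assertions of [2]. The correlations are indeed large. By Theorem 3, their momentum-weighted absolute volume is not even bounded by a multiple of $1/n$, the estimate suggested in [2,6] for the correlation volume.

But their size is no obstacle to the kinetic equation. The collision term samples $V_1$ only on incoming states. There, by (4), its flux-weighted norm is at most $2\mathcal E$, which by (21) is small at all times. Relation (1) integrates over outgoing states as well. Theorem 4 identifies the limits of these integrals as the density derivatives of the Boltzmann–Lorentz solution itself.

Some questions are not settled here. I have not proved a diffusive upper bound or a central limit theorem at fixed density. The power $t^{-d/2}$ cannot be improved whenever the spreading is normal, but the exponent $2/3$ comes from the crude bound (7) on the mean speed and need not be optimal. The factor $N^{k/2}$ in (16) ignores possible cancellations in the signed integrals $W_k$. Finally, the uniformity in Theorem 4 refers to the norms stated there, and not to total variation on the whole space.
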